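\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\U}{\mathcal U}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title{A Noncommutative Jewett--Krieger Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every ergodic automorphism of a von Neumann algebra with separable predual, preserving a faithful normal state, has a strictly ergodic $C^*$--model. There is no restriction on the type of the algebra. On a factor, the model can be chosen to contain all eigenoperators and a unitary conjugate of any given separable subalgebra. The proof for factors implements an equivariant quantum channel approximately inside the algebra. As applications, we characterize disjointness of ergodic tracial systems by convergence of ergodic averages in operator norm, and we obtain a Wiener--Wintner theorem in norm.
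\end{abstract}
\maketitle

\section{Introduction}

The time averages of an ergodic transformation converge in mean, while those of a uniquely ergodic homeomorphism converge uniformly. The Jewett--Krieger theorem says that the second situation is no more special than the first: every ergodic transformation of a standard probability space is isomorphic to a strictly ergodic homeomorphism. R. Jewett proved this for weakly mixing transformations \cite{Je}, and W. Krieger in general \cite{Kr}. Other proofs appear in \cite{HR} and \cite{BF}, and B. Weiss gave a relative version \cite{We}; see \cite{Gl} for an account. In algebraic terms, $L^\infty(X,\mu)$ contains a separable, weakly dense, invariant $C^*$--subalgebra on which $\mu$ is the only invariant state.

Unique ergodicity of noncommutative $C^*$--dynamical systems has a literature of its own, e.g. \cite{Av}, \cite{AD}, \cite{FM}, \cite{DF}, \cite{Fi}, and $C^*$--models of $W^*$--dynamical systems are considered in \cite{Yo}. This work begins with a given $C^*$--algebra. The Jewett--Krieger problem goes in the other direction: \emph{does every ergodic $W^*$--dynamical system have a uniquely ergodic $C^*$--model?} The answer is known to be yes for abelian algebras, for compact systems (cf. \cite{HLS}), and for particular examples such as free and $q$--deformed shifts \cite{AD}, \cite{DF}. The obvious model often fails. For the tracial Bernoulli shift it is a spin chain with a great many invariant states. The closest general result we know is Lance's theorem \cite{La}, which gives uniform convergence only after cutting by a projection. To our knowledge the problem has remained open, even for automorphisms of the hyperfinite $\mathrm{II}_1$ factor, although the isomorphism problem for Bernoulli shifts of that factor has recently been solved \cite{NP}.

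The classical proofs locate the orbit segments on which an average is far from its mean and overwrite them with typical segments. A factor has no orbit segments. The exceptional set is replaced by an operator that need not commute with the observables, and cutting by it destroys their algebraic relations.

Our substitute can be described in terms of the joining theory of Bannon, Cameron and Mukherjee \cite{BCM}. They identify joinings with equivariant quantum channels and with pointed correspondences, and they prove that the eigenvectors of an ergodic system are given by unitaries in the centralizer of the state. From these unitaries we build a self--joining that takes positive operators of small expectation to operators of small norm (Lemma \ref{joining}). We then realize its correspondence approximately inside the algebra, by an almost invariant operator whose distant translates have almost orthogonal ranges (Proposition \ref{implement}). Rotating the exceptional operator into that range makes its time average small in norm (Lemma \ref{rotation}). The rotation is an inner automorphism, so it respects all algebraic relations, and it almost commutes with the dynamics in norm, so it can be iterated.

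Our main result is that \emph{every ergodic state--preserving automorphism of a von Neumann algebra with separable predual has a strictly ergodic model} (Theorem \ref{main}). We assume neither a trace, nor injectivity, nor asymptotic commutativity. For factors we prove more: the model may contain every eigenoperator, and any separable subalgebra can be moved into it by a unitary close to $1$ (Theorem \ref{factor}). It follows that two ergodic tracial systems are disjoint exactly when the maximal tensor product of their strictly ergodic models is uniquely ergodic (Corollary \ref{disjoint}). We also determine which ergodic tracial systems have uniquely weakly mixing models (Corollary \ref{uwm}), and we obtain norm convergence of Wiener--Wintner averages on a weakly dense subalgebra (Corollary \ref{ww}).

Several ingredients are borrowed. Spreading an operator along a tower to make it almost invariant is the technique of Berg \cite{Be}, as used by Kishimoto \cite{Ki}. Our towers come from Connes' characterization of outer automorphisms \cite{Co}. In the $\mathrm{II}_1$ case we use Popa's free independence theorem \cite{Po1}, \cite{Po2} and Shlyakhtenko's realization of correspondences by creation operators \cite{Sh}; free independence is applied to a different ergodicity problem in \cite{MV}. When the center is diffuse we combine the classical method of nested towers (cf. \cite{We}, \cite{Gl}) with a form of Dixmier averaging.

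The paper is organized in the following way. Background is collected in \S2. In \S3 we construct and implement the self--joining, and in \S4 we use it to treat factors. Algebras with center are handled in \S5, and the applications occupy \S6.

\section{Preliminaries}

\subsection{Systems and Models}
A \textbf{system} $\mathfrak M=(M,\varphi,\alpha)$ consists of a von Neumann algebra $M$ with separable predual, a faithful normal state $\varphi$, and a $\varphi$--preserving automorphism $\alpha$. We write
\[
\norm{a}_\varphi=\varphi(a^*a)^{1/2},\qquad A_n(a)=\frac1n\sum_{j=0}^{n-1}\alpha^j(a).
\]
On the unit ball, $\norm{\cdot}_\varphi$ gives a complete metric for the strong topology. The system is \textbf{ergodic} if $\alpha$ fixes only scalars. By the mean ergodic theorem \cite{KS}, this is equivalent to $\norm{A_n(a)-\varphi(a)}_\varphi\to0$ for all $a\in M$. We often use
\begin{equation}\label{basic}
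\norm{A_N(A_n(a))-A_N(a)}\le \frac{2n}{N}\norm a,\qquad A_n(a)^2\le A_n(a^2)\ \text{ if }a=a^*.
\end{equation}

\begin{definition}
A \textbf{model} of $\mathfrak M$ is a separable, unital, weakly dense $C^*$--subalgebra $\A\subseteq M$ with $\alpha(\A)=\A$. It is \textbf{strictly ergodic} if the faithful state $\varphi|_{\A}$ is its only invariant state.
\end{definition}

For any automorphism of a unital $C^*$--algebra,
\begin{equation}\label{KB}
\norm{A_n(a)}\to0\iff\text{every invariant state vanishes at }a,
\end{equation}
because weak$^*$ limit points of $\psi_n\circ A_n$ are invariant for any states $\psi_n$. Thus a model is strictly ergodic if and only if $A_n(a)\to\varphi(a)$ in norm for all $a\in\A$. In particular, only ergodic systems can have such a model.

To verify strict ergodicity we use the following observation. If for each $\eps>0$ some average $A_N(a)$ is within $\eps$ of a scalar, then all invariant states agree at $a$ and at its translates.

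\subsection{Joinings and Eigenoperators}
Following \cite{BCM}, a \textbf{joining} of two systems is a state on the algebraic tensor product of the first algebra with the opposite of the second that has the given marginals and is invariant under the diagonal automorphism and the diagonal modular group. The systems are \textbf{disjoint} if the product state is the only joining. By \cite[Theorem 4.6]{BCM}, joinings correspond to unital completely positive maps that preserve the states and intertwine both the automorphisms and the modular groups. The GNS space of a joining is the correspondence of the associated map.

Let $\mathfrak M$ be ergodic, and let $\Lambda\subseteq\mathbb T$ be the set of eigenvalues of $\alpha$ on $L^2(M,\varphi)$. By \cite[Theorem 6.10]{BCM} (compare \cite{St2}), every eigenvector is a multiple of a unitary in the centralizer of $\varphi$. We fix such unitaries $t_\lambda$, the \textbf{eigenoperators}, with $\alpha(t_\lambda)=\lambda t_\lambda$ and $t_1=1$. By ergodicity each eigenspace is one--dimensional. Hence $\Lambda$ is a countable group, and
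\[
t_\lambda t_\mu\in\mathbb Tt_{\lambda\mu},\qquad\varphi(t_\lambda^*t_\mu)=\delta_{\lambda\mu}.
\]
The automorphisms $\gamma_\lambda=\Ad t_\lambda$ commute with $\alpha$, and they preserve $\varphi$ because $t_\lambda$ is in the centralizer. So the abelian group $\Gamma=\mathbb Z\times\Lambda$ has a $\varphi$--preserving action
\[
\beta_{(j,\lambda)}=\alpha^j\gamma_\lambda .
\]

\subsection{Type and Outerness}
Let $\E$ be the $\varphi$--preserving conditional expectation onto the center of $M$. It commutes with $\alpha$, as does the modular group $\sigma^\varphi$. The next lemma is known (cf. \cite{St1}); we include its short proof.

\begin{lemma}\label{type}
Let $\mathfrak M$ be ergodic.
\begin{enumerate}
\item Either $\varphi$ is a trace or $M$ is of type $\mathrm{III}$.
\item If $M$ is an infinite--dimensional factor, then $\alpha^j$ is outer for all $j\ne0$.
\end{enumerate}
\end{lemma}

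\begin{proof}
(1) The semifinite summand of $M$ is invariant, so we may assume that $M$ is semifinite. Then $\sigma^\varphi_s=\Ad w_s$ for a strongly continuous unitary group $(w_s)$ in $M$. Since $\alpha$ commutes with $\sigma_s^\varphi$, we have $\alpha(w_s)=z_sw_s$ with $z_s$ a central unitary. Hence $\E(w_s)^*w_s$ is fixed by $\alpha$, and so equals the scalar $\norm{\E(w_s)}_\varphi^2$. This scalar is nonzero for small $s$, and then $w_s$ is central. Thus $\sigma^\varphi$ is trivial.

(2) Suppose that $\alpha^p=\Ad w$ with $p\ge1$. Then $\alpha(w)=\lambda w$ for a scalar $\lambda$, and $\lambda^p=1$ since $\alpha^p(w)=w$. So $w^p$ is fixed, hence scalar, and $\alpha^m=\mathrm{id}$ for $m=p^2$. Every nonzero projection $e$ then satisfies $\varphi(e)1=A_m(e)\ge e/m$. This forces $M$ to be finite--dimensional.
\end{proof}

\section{Implementing a Self--Joining}

In \S3 and \S4, $\mathfrak M$ is ergodic and $M$ is an infinite--dimensional factor. By Lemma \ref{type}, either $M$ is of type $\mathrm{III}$, or $M$ is of type $\mathrm{II}_1$ and $\varphi$ is its trace. For a finite nonempty set $F\subseteq\Lambda$ define
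\[
\Psi_F(a)=\frac1{|F|}\sum_{\lambda,\mu\in F}\varphi(t_\lambda^*at_\mu)\,t_\lambda t_\mu^*,\qquad a\in M.
\]
For $F=\{1\}$ this is the trivial joining. In general it is a Fej\'er mean for the relatively independent joining over the subsystem generated by the eigenoperators.

\begin{lemma}\label{joining}
The map $\Psi_F$ is a self--joining of $\mathfrak M$, and each of its summands commutes with $\alpha$. For $a\ge0$ we have $\norm{\Psi_F(a)}\le|F|\varphi(a)$.
\end{lemma}

\begin{proof}
The map $a\mapsto(\varphi(t_\lambda^*at_\mu))_{\lambda,\mu}$ is completely positive, and hence so is $\Psi_F$. The $t_\lambda$ are orthonormal and lie in the centralizer, so $\Psi_F$ is unital, preserves $\varphi$ and commutes with $\sigma^\varphi$. Replacing $a$ by $\alpha(a)$ multiplies $\varphi(t_\lambda^*at_\mu)$ by $\lambda\bar\mu$, which is the eigenvalue of $t_\lambda t_\mu^*$. Finally, for $a\ge0$ the Cauchy--Schwarz inequality and the centralizer property give $|\varphi(t_\lambda^*at_\mu)|\le\varphi(a)$.
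\end{proof}

For an element $v$, write $v_g=\beta_g(v)$. Suppose that
\begin{equation}\label{rel}
v_{(i,\lambda)}^*\,a\,v_{(j,\mu)}=\delta_{ij}\,\varphi(t_\lambda^*at_\mu)\,t_\lambda t_\mu^*\qquad(a\in M).
\end{equation}
Then the $v_g$ are isometries with orthogonal ranges. Moreover, for any $L\geq1$ and $J=\{0,\dots,L-1\}\times F$, the isometry $W=|J|^{-1/2}\sum_{g\in J}v_g$ satisfies
\begin{equation}\label{dilation}
W^*aW=\Psi_F(a).
\end{equation}
So $W$ plays the role of the cyclic vector in the correspondence of $\Psi_F$, and it is almost invariant when $J$ is a F\o lner set. We now look for approximate solutions of Eq. \eqref{rel}.

\begin{lemma}\label{excise}
Given a finite set $\mathcal F\subseteq M$, an integer $m\ge1$ and $\eta>0$, there is a nonzero projection $e\in M$ with
\[
\norm{e\,b\,\alpha^k(e)-\delta_{k0}\,\varphi(b)e}\le\eta\qquad(b\in\mathcal F,\ |k|\le m).
\]
\end{lemma}

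\begin{proof}
As a $C^*$--algebra, $M$ is simple, unital and infinite--dimensional. By Glimm's lemma \cite[11.2.4]{Di}, $\varphi$ is a weak$^*$ limit of pure states. For a pure state $\psi$ there is a net of positive elements $c$ of norm one with $\norm{cbc-\psi(b)c^2}\to0$ for all $b$ \cite{AAP}. A spectral projection of a suitable $c$, for a small interval around $1$, gives a nonzero projection satisfying the estimates with $k=0$.

All the estimates pass to subprojections, so the remaining ones may be arranged one at a time. Since $b$ is a linear combination of unitaries, it suffices to treat a unitary $b$. For $k\ne0$ the automorphism $\theta=\Ad b\circ\alpha^k$ is outer by Lemma \ref{type}. By \cite[Theorem 1.2.1]{Co}, every nonzero projection then has nonzero subprojections $e$ with $\norm{e\theta(e)}$ arbitrarily small. As $\norm{e\theta(e)}=\norm{eb\alpha^k(e)}$, we are done.
\end{proof}

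Fix a free ultrafilter $\U$ on $\mathbb N$. In the $\mathrm{II}_1$ case, $M^\U$ denotes the tracial ultrapower, on which $\Gamma$ acts coordinatewise.

\begin{proposition}\label{implement}
Let $I\subseteq\Gamma$ and $\mathcal F\subseteq M$ be finite, and let $\eta>0$.
\begin{enumerate}
\item If $M$ is of type $\mathrm{III}$, there is an isometry $v\in M$ for which Eq. \eqref{rel} holds up to $\eta$ in norm, for all $a\in\mathcal F$ and all indices in $I$.
\item There is a nonzero projection $e\in M$ such that every partial isometry $v\in M$ with $vv^*\le e$ satisfies $\norm{v_g^*v_h}\le\eta$ for distinct $g,h\in I$.
\item If $M$ is of type $\mathrm{II}_1$, there are a unital $C^*$--algebra $\mathcal T\supseteq M$, an action of $\Gamma$ on $\mathcal T$ extending $\beta$, and an isometry $v\in\mathcal T$ satisfying Eq. \eqref{rel} exactly. The $C^*$--algebra generated by $M$ and the elements $v_g+v_g^*$ embeds equivariantly in $M^\U$, by a map that is the identity on $M$.
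\end{enumerate}
\end{proposition}

\begin{proof}
For any $v\in M$ we have
\[
v_{(i,\lambda)}^*av_{(j,\mu)}=\alpha^i\big(t_\lambda\,v^*b\,\alpha^{j-i}(v)\,t_\mu^*\big),\qquad b=t_\lambda^*\alpha^{-i}(a)t_\mu .
\]
Apply Lemma \ref{excise} to the finitely many $b$ and $j-i$ that arise from $\mathcal F\cup\{1\}$ and $I$. If $vv^*\le e$, then $v^*b\,\alpha^{j-i}(v)$ is within $\eta$ of $\delta_{ij}\varphi(b)v^*v$. Taking $a=1$ gives (2). In type $\mathrm{III}$ we may take $v^*v=1$ and $vv^*=e$. Then (1) follows, because $\varphi(b)\alpha^i(t_\lambda t_\mu^*)=\varphi(t_\lambda^*at_\mu)t_\lambda t_\mu^*$ by Lemma \ref{joining}.

For (3), let $P=M\rtimes_\alpha\mathbb Z$, with trace $\tau$ and canonical unitary $U$. By outerness, $M'\cap P=\mathbb C$. Popa's theorem (\cite{Po1}, \cite[Theorem 0.1]{Po2}) states that for such an inclusion of separable $\mathrm{II}_1$ factors, $M^\U$ contains a diffuse abelian subalgebra that is free from $P$ in $P^\U$. Choose a standard semicircular element $s$ in that subalgebra.

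Now represent $P$ and the unilateral shift $v$ on the free product of the pointed Hilbert spaces $L^2(P)$ and $\ell^2(\mathbb N)$, and let $\mathcal T=C^*(P,v)$. The range of $v$ is spanned by words beginning with a letter from the second space. An element of $P$ of trace zero sends these to words beginning with a letter from the first, and $v^*$ kills such words. Hence $v^*bv=\tau(b)1$ for all $b\in P$.

Let $g=(j,\lambda)$ act on $\mathcal T$ by $\Ad T_g$, where $T_g=U^jt_\lambda$. The $T_g$ form a projective representation, so this is an action. We have $v_g^*av_h=\tau(T_g^*aT_h)T_gT_h^*$, which is Eq. \eqref{rel} by Lemma \ref{joining}. The element $v+v^*$ is standard semicircular and free from $P$, and the vacuum is cyclic for $C^*(P,v+v^*)$. Since the trace of $P^\U$ is faithful, there is an isomorphism $C^*(P,v+v^*)\to C^*(P,s)$ that fixes $P$ and sends $v+v^*$ to $s$. It sends $v_g+v_g^*$ to $\beta_g(s)\in M^\U$.
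\end{proof}

\section{Models on Factors}

We fix some data. Let $E\subseteq\Lambda$ be finite and symmetric, and let $\delta\le1/2$ be the reciprocal of an integer. Choose a finite nonempty $F\subseteq\langle E\rangle$ with $|\lambda F\triangle F|\le\delta^2|F|$ for all $\lambda\in E$. For $n\ge1$ put $L=n\delta^{-2}$, $N=n\delta^{-3}$, and
\[
J_n=\{0,\dots,L-1\}\times F,\qquad I_n=\{0,\dots,N-1\}\times(F\cup EF).
\]
Let $\osc_n(a)$ be the largest of the numbers $\norm{\alpha^j(a)-a}$ for $|j|\le n$ and $\norm{\gamma_\lambda(a)-a}$ for $\lambda\in E$. Word lengths in $\langle E\rangle$ and $\mathbb Z\times\langle E\rangle$ refer to the obvious generators. Constants implicit in $O(\cdot)$ are absolute.

\subsection{Almost Invariant Cutoffs}
The first lemma supplies the operators that replace exceptional sets.

\begin{lemma}\label{cutoff}
\leavevmode
\begin{enumerate}
\item Let $x\in M$ be a self--adjoint contraction with $\varphi(x)=0$, and let $\kappa>0$. There are $n\ge1$ and a positive contraction $f\in M$ with
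\[
\osc_n(f)\le\delta,\qquad\norm{(1-f)A_n(x)}\le\delta,\qquad\varphi(f)\le\kappa.
\]
\item Suppose that $\varphi$ is a trace, and let $n\geq1$. For each projection $p$ there is a positive contraction $f$ with $fp=p$ and $\osc_n(f)\le\delta$, whose support has trace at most $C_n\varphi(p)$. Here $C_n$ does not depend on $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $b=A_m(x)$, take $n\ge4m/\delta$, and set
\[
h=\frac4{\delta^2n}\sum_{j\in\mathbb Z,\ \lambda\in\langle E\rangle}e^{-\delta|j|/n-\delta|\lambda|}\,\beta_{(j,\lambda)}(b^2),\qquad f=h(1+h)^{-1}.
\]
The sum $\Omega=\sum_\lambda e^{-\delta|\lambda|}$ is finite because $\langle E\rangle$ has polynomial growth. Hence $\varphi(f)\le\varphi(h)\le12\,\Omega\,\delta^{-3}\norm b_\varphi^2$, which is at most $\kappa$ for large $m$.

Each automorphism $\theta$ in the definition of $\osc_n$ satisfies $\theta^{\pm1}(h)\le e^\delta h$. The function $\chi(s)=s/(1+s)$ is operator monotone, and $\chi(e^\delta s)\le\chi(s)+\delta/4$. So $\theta^{\pm1}(f)\le f+\delta/4$, and $\osc_n(f)\le\delta$.

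By Eq. \eqref{basic}, $h\ge2\delta^{-2}A_n(b^2)\ge2\delta^{-2}A_n(b)^2$. Since $(1-f)h(1-f)\le1/4$, we get $\norm{(1-f)A_n(b)}\le\delta/2$. Finally $\norm{A_n(b)-A_n(x)}\le2m/n\le\delta/2$.

(2) Let $p_i$ be the join of the $\beta_g(p)$ over $g\in\mathbb Z\times\langle E\rangle$ with $|g|\le i$. Put $m=n/\delta$ and $f=\frac1m\sum_{i<m}p_i$. For a generator $g$ we have $\beta_g(p_i)\le p_{i+1}$, so $\beta_g(f)\le f+1/m$. The generating set is symmetric, and therefore $\norm{\beta_g(f)-f}\le|g|/m$ for all $g$. The support of $f$ is $p_{m-1}$, a join of a bounded number of translates of $p$.
\end{proof}

\subsection{The Rotation}

\begin{lemma}\label{rotation}
Let $\B\supseteq M$ be a unital $C^*$--algebra with an action of $\Gamma$ extending $\beta$. Let $x\in M$ be a self--adjoint contraction and $f\in M$ a positive contraction with $\osc_n(f)\le\delta$ and $\norm{(1-f)A_n(x)}\le\vartheta$, where $\vartheta\ge\delta$. Let $v\in\B$ be a partial isometry, put $W=|J_n|^{-1/2}\sum_{g\in J_n}v_g$, and assume that
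\begin{enumerate}
\item[(a)] $\norm{v_g^*v_h}\le\delta/|I_n|$ for distinct $g,h\in I_n$;
\item[(b)] $v_g^*v_gf=f$ for $g\in J_n$;
\item[(c)] $\norm{fW}\le\delta$.
\end{enumerate}
Then $\norm W\le\sqrt2$ and $\norm{A_N(WW^*)}\le2\delta$. If $D\in\B$ is skew--adjoint with $\norm{D-(Wf-fW^*)}\le2\delta$, then the unitary $u=e^{\pi D/2}$ satisfies
\[
\osc_n(D)=O(\delta),\qquad\osc_n(u)=O(\delta),\qquad\norm{A_N(uxu^*)}=O(\vartheta).
\]
\end{lemma}

\begin{proof}
By (a), the row $\mathbf v=(v_g)_{g\in I_n}$ satisfies $\norm{\mathbf v}^2\le1+\delta\le2$. The element $W$ is the product of $\mathbf v$ with the normalized indicator vector of $J_n$, so $\norm W\le\sqrt2$. Translating $J_n$ by $(j,1)$ with $0\le j\le n$, or by $(0,\lambda)$ with $\lambda\in E$, keeps it in $I_n$ and changes that vector by at most $\sqrt2\,\delta$. Hence $\osc_n(W)\le2\delta$. The bound on $\osc_n(D)$ follows, and so does the bound on $\osc_n(u)$, since the exponential is Lipschitz on skew--adjoint elements.

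The translates of $J_n$ by $(kL,1)$, $0\le k<1/\delta$, are disjoint subsets of $I_n$. Thus $\sum_k\alpha^{kL}(WW^*)\le\mathbf v\mathbf v^*\le2$, and
\[
\norm{A_N(WW^*)}=\Big\Vert A_L\Big(\delta\sum_k\alpha^{kL}(WW^*)\Big)\Big\Vert\le2\delta .
\]

Let $y=A_n(x)$, and write $a\approx b$ if $\norm{a-b}=O(\vartheta)$. By (a) and (b), $W^*Wf\approx f$. Also $fy\approx y$, and (c) gives $W^*y\approx W^*fy\approx0$. As $\norm D\le4$, we obtain
\[
Dy\approx Wy,\qquad D^2y\approx WfWy-fW^*Wy\approx-y.
\]
The function $(e^{i\pi s/2}-is)/(1-s^2)$ extends to a bounded continuous function on $\mathbb R$. So $u-D$ is $1+D^2$ multiplied by an element of norm $O(1)$, and $uy\approx Dy\approx Wy$. It follows that
\[
A_n(uxu^*)\approx uyu^*\approx WyW^*.
\]
Since $-WW^*\le WyW^*\le WW^*$, applying $A_N$ and Eq. \eqref{basic} completes the proof.
\end{proof}

\begin{proposition}\label{perturb}
Let $x=x^*\in M$, let $E\subseteq\Lambda$ be finite, and let $\eps>0$. There are a unitary $u\in M$ and an integer $N$ such that
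\[
\norm{u-1}_\varphi<\eps,\qquad\osc_1(u)<\eps,\qquad\norm{A_N(uxu^*)-\varphi(x)}<\eps.
\]
\end{proposition}

\begin{proof}
We may assume that $E$ is symmetric, $\norm x\le1$ and $\varphi(x)=0$. It suffices to bound the three quantities by $O(\sqrt\delta)$. Take $n$ and $f$ from Lemma \ref{cutoff}(1) with $\kappa=\delta^2/(2|F|)$. By Lemma \ref{joining},
\begin{equation}\label{small}
\norm{\Psi_F(f^2)}\le\delta^2/2.
\end{equation}
Note that $\norm{e^{\pi D/2}-1}_\varphi\le\frac\pi2\norm D_\varphi$ for every skew--adjoint $D$.

\smallskip\noindent\textbf{Type $\mathrm{III}$.} Take the isometry $v$ of Proposition \ref{implement}(1) for $I_n$, $\mathcal F=\{1,f^2\}$ and $\eta=\delta^2/(2|I_n|)$. Conditions (a) and (b) of Lemma \ref{rotation} hold. The element $W^*f^2W$ is within $|J_n|\eta$ of $\Psi_F(f^2)$, so (c) follows from Eq. \eqref{small}. Let $D=Wf-fW^*$. We have $\varphi(WW^*)=\varphi(A_N(WW^*))\le2\delta$, whence
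\[
\norm D_\varphi\le\sqrt2\,\norm f_\varphi+\varphi(WW^*)^{1/2}=O(\sqrt\delta).
\]
Thus $u=e^{\pi D/2}$ is as required.

\smallskip
In type $\mathrm{II}_1$ there is no room for an isometry with small range. We first solve the problem in the ultrapower and then correct the error made in lifting the solution.

\smallskip\noindent\textbf{Type $\mathrm{II}_1$, Step 1.} Take $v\in\mathcal T$ from Proposition \ref{implement}(3). Conditions (a) and (b) hold, $W$ is an isometry, and (c) follows from Eqs. \eqref{dilation} and \eqref{small}. Put
\[
D=(W+W^*)f-f(W+W^*).
\]
It differs from $Wf-fW^*$ by $W^*f-fW$, which has norm at most $2\delta$. So Lemma \ref{rotation} applies. By Proposition \ref{implement}(3) we may regard $D$ as an element of $M^\U$. There $\norm D\le4$ and $\norm D_2\le4\delta$, and for an absolute constant $C\ge1$,
\begin{equation}\label{ultra}
\osc_1(D)\le C\delta,\qquad\norm{A_N(e^{\pi D/2}xe^{-\pi D/2})}\le C\delta.
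\end{equation}

\noindent\textbf{Step 2.} Represent $D$ by skew--adjoint elements $D_k\in M$ of norm at most $4$. Let $q_k$ be the join, over the generators $g$ of $\mathbb Z\times\langle E\rangle$, of the spectral projections of $|\beta_g(D_k)-D_k|$ for $(2C\delta,\infty)$. By Eq. \eqref{ultra}, $\varphi(q_k)\to0$ along $\U$. Lemma \ref{cutoff}(2) gives positive contractions $f_k$ with $f_kq_k=q_k$, $\osc_1(f_k)\le\delta$ and $\varphi(f_k)\to0$. Then $D_k'=(1-f_k)D_k(1-f_k)$ also represents $D$. Since $1-f_k=(1-q_k)(1-f_k)$, we have
\[
\osc_1(D_k')\le2C\delta+8\delta.
\]
Put $u_k=e^{\pi D'_k/2}$ and $x_k=u_kxu_k^*$. Then $\osc_1(u_k)=O(\delta)$ and $\lim_\U\norm{u_k-1}_\varphi=O(\delta)$. By Eq. \eqref{ultra}, the spectral projection $p_k$ of $|A_N(x_k)|$ for $(2C\delta,\infty)$ satisfies $\varphi(p_k)\to0$. Observe that $N$ does not depend on $k$.

\smallskip\noindent\textbf{Step 3.} We apply Lemma \ref{rotation} again, now in $M$, to $x_k$ and with $N$ in the role of $n$. Take $e$ from Proposition \ref{implement}(2) for the set $I_N$ and $\eta=\delta/|I_N|$. Let $f'$ be the cutoff of $p_k$ at scale $N$ given by Lemma \ref{cutoff}(2), so that $\norm{(1-f')A_N(x_k)}\le2C\delta$. Let $r$ be its support, and put
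\[
r'=\bigvee_{g\in J_N}\beta_g^{-1}(r).
\]
Then $\varphi(r')\to0$ along $\U$. Fix $k$ with $\varphi(r')\le\min\{\delta^2,\varphi(e)/2\}$ and $\norm{u_k-1}_\varphi=O(\delta)$.

The projection $e\wedge(1-r')$ has trace at least $\varphi(e)-\varphi(r')\ge\varphi(r')$. So there is $v'\in M$ with $v'^*v'=r'$ and $v'v'^*\le e\wedge(1-r')$. Condition (a) holds by the choice of $e$. For $g\in J_N$ we have $\beta_g(r')\ge r$. This gives (b), and also $f'v'_g=0$, which gives (c).

Let $W'$ be the corresponding sum, and put $D'=W'f'-f'W'^*$. Then $\norm{D'}_\varphi\le2\sqrt2\,\norm{f'}_\varphi=O(\delta)$. By Lemma \ref{rotation} with $\vartheta=2C\delta$, the unitary $u=e^{\pi D'/2}u_k$ and the integer $N\delta^{-3}$ satisfy all three estimates.
\end{proof}

\subsection{Passage to the Limit}

\begin{theorem}\label{factor}
Let $\mathfrak M$ be an ergodic system on an infinite--dimensional factor. Let $\A_0\subseteq M$ be a separable $C^*$--subalgebra, and let $\eps>0$. There are a unitary $w\in M$ with $\norm{w-1}_\varphi\le\eps$ and a strictly ergodic model of $\mathfrak M$ that contains $w\A_0w^*$ and every eigenoperator.
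\end{theorem}

\begin{proof}
Choose self--adjoint contractions $x_1,x_2,\dots$ generating a weakly dense $C^*$--algebra that contains $\A_0$. Consider the real and imaginary parts of monomials in the $t_\lambda$ and in self--adjoint variables $\xi_{i,j}$ ($i\ge1$, $j\in\mathbb Z$). List them as $P_1,P_2,\dots$, each appearing infinitely often. For a unitary $w$, let $P[w]$ be the value of $P$ at $\xi_{i,j}=\alpha^j(wx_iw^*)$. If $E$ contains the eigenvalues occurring in $P$, then for all unitaries $u,w$,
\begin{align}
\norm{P[uw]-uP[w]u^*}&\le C_P\osc_1(u),\label{cov1}\\
\norm{A_N(P[uw])-uA_N(P[w])u^*}&\le C_{P,N}\osc_1(u).\label{cov2}
\end{align}
Indeed, $\norm{\alpha^j(u)-u}\le|j|\osc_1(u)$ and $\norm{t_\lambda-ut_\lambda u^*}\le\osc_1(u)$.

We construct unitaries $w_0=1,w_1,w_2,\dots$, integers $N_k$ and scalars $c_k$ with
\begin{gather}
\norm{A_{N_l}(P_l[w_k])-c_l}<2^{-l}\qquad(1\le l\le k),\label{ind}\\
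\norm{w_k-w_{k-1}}_\varphi+\norm{w_k^*-w_{k-1}^*}_\varphi\le2^{-k}\eps.\label{cauchy}
\end{gather}
Given $w_{k-1}$, apply Proposition \ref{perturb} to $x=P_k[w_{k-1}]$, with $E$ containing the eigenvalues occurring in $P_1,\dots,P_k$. With the resulting $u$ and $N$, put $w_k=uw_{k-1}$, $N_k=N$ and $c_k=\varphi(x)$.

Suppose the tolerance in Proposition \ref{perturb} is small enough. Then the strict inequalities \eqref{ind} for $l<k$ persist by Eq. \eqref{cov2}. The one for $l=k$ holds by Eq. \eqref{cov1}, whose constant does not depend on $N_k$. Eq. \eqref{cauchy} holds because $u$ and $u^*$ are as close to $1$ strongly as we please.

By Eq. \eqref{cauchy}, $w_k$ converges $*$--strongly to a unitary $w$ with $\norm{w-1}_\varphi\le\eps$. Norm balls are strongly closed, so $\norm{A_{N_l}(P_l[w])-c_l}\le2^{-l}$ for all $l$. The elements $P_l[w]$ span a dense subspace of the model generated by the $\alpha^j(wx_iw^*)$ and the $t_\lambda$. All invariant states agree on them, so this model is strictly ergodic.
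\end{proof}

\section{Models in General}

\subsection{Words and Towers}
Suppose now that $\mathfrak M$ is ergodic and has diffuse center $L^\infty(X,\mu)$. On the center, $\alpha(g)=g\circ T$ for an ergodic aperiodic transformation $T$. Inner perturbations do not move the center, so we must also overwrite orbit segments.

List the real and imaginary parts of monomials in self--adjoint variables $\xi_{i,j}$ ($i\ge1$, $j\ge0$) as $P_1,P_2,\dots$. Do so in such a way that each appears infinitely often and $P_k$ involves only indices $i\le k$. Let $R_k$ bound the indices $j$ in $P_k$, and put $\eps_k=2^{-k}$. For a tuple $x=(x_i)$ of self--adjoint contractions, $P_k[x]$ is the value of $P_k$ at $\xi_{i,j}=\alpha^j(x_i)$.

A \textbf{word} of length $h$ over a central projection $z$ is a sequence $w=(w_0,\dots,w_{h-1})$ of tuples of self--adjoint contractions in $Mz$. At stage $k$ of the construction we shall choose a scalar $c_k\in[-1,1]$ and an integer $H_k$. Put
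\[
S_k(w)=\sum_{0\le j<h-R_k}\big(P_k(w_j,\dots,w_{j+R_k})-c_kz\big).
\]
Each summand has norm at most $2$.

\begin{definition}
Every word is \textbf{$0$--legal}. A word $w$ of length $h$ is a \textbf{$k$--block} if it is $(k-1)$--legal, $R_k/\eps_k\le h\le H_k$, and $\norm{S_k(w)}\le6\eps_kh$. A word over $z$ is \textbf{$k$--legal} if $z$ is a countable sum of central projections over each of which the word is a concatenation of $k$--blocks.
\end{definition}

A $k$--legal word is $l$--legal for $l\le k$, and $k$--legality depends only on the first $k$ entries of the tuples. It is preserved by concatenation, by central cut--downs and central direct sums, by inner automorphisms, and by powers of $\alpha$.

A word $w$ over $z_0\ne0$ can be \textbf{transported} to any central projection $z$. By ergodicity $z=\sum_mz_m$ with central projections $z_m\le\alpha^m(z_0)$, and we take $\sum_mz_m\alpha^m(w)$. Transport preserves legality and does not increase $\norm{S_k}$.

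A \textbf{base} is a nonnull set $B\subseteq X$ with bounded first return time. Let $B_h$ be the part of $B$ with return time $h$. The central projections $\alpha^{-j}(1_{B_h})$, $0\le j<h$, sum to $1$, so
\begin{equation}\label{tower}
\varphi(a)=\sum_h\sum_{j<h}\varphi\big(1_{B_h}\alpha^j(a)\big).
\end{equation}
The \textbf{columns} of a tuple $x$ over $B$ are the words $(1_{B_h}\alpha^j(x))_{0\le j<h}$. They determine $x$, and they may be prescribed freely.

\begin{lemma}\label{uniform}
If the columns of $x$ over some base are $k$--legal, then for all $N$,
\[
\norm{A_N(P_k[x])-c_k}\le8\eps_k+4H_k/N .
\]
\end{lemma}

\begin{proof}
The translates of the columns are $k$--legal. So after a countable central partition, the word $(\alpha^j(x))_{0\le j<N}$ is a concatenation of $k$--blocks, apart from at most $H_k$ positions at each end. The sum of $\alpha^j(P_k[x])-c_k$ over the positions of a block of length $h$ has norm at most $6\eps_kh+2R_k\le8\eps_kh$. Each remaining position contributes at most $2$.
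\end{proof}

\begin{proposition}\label{repaint}
Let $x=(x_1,\dots,x_k)$ have $(k-1)$--legal columns over a base $B$, and put $c_k=\varphi(P_k[x])$. There are an integer $H_k$, a base $B'$ and a tuple $x'$ whose columns over $B'$ are $k$--blocks, such that $\norm{x'_i-x_i}_\varphi\le\eps_k$ for $i\le k$.
\end{proposition}

\begin{proof}
Write $\eps=\eps_k$ and $R=R_k$, and let $H$ bound the return time to $B$. Choose an integer $K\ge8/\eps$ so large that every self--adjoint unitary $u$ with $\norm{u-1}_\varphi^2\le16/K$ satisfies $\norm{ux_iu-x_i}_\varphi\le\eps/2$ for $i\le k$. Below, $n$ is a large integer, and $o(1)$ refers to $n\to\infty$.

\smallskip\noindent\textbf{Step 1: A taller tower.} Let $B'\subseteq B$ be maximal, modulo null sets, subject to $B'\cap T^jB'=\emptyset$ for $0<j<n$. By aperiodicity, almost every point of $B$ is within fewer than $n$ steps of $B'$. So the return time to $B'$ lies between $n$ and $2n+H\le3n$.

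Partition $B'$ into finitely many sets $Y$, on each of which the return time $h=h_Y$ and the pattern of visits to $B$ before returning are constant. Cut the column over $1_Y$ at visits to $B$ into $K$ consecutive subwords $w^1,\dots,w^K$, whose lengths $h_l$ are within $H$ of $h/K$. These subwords are $(k-1)$--legal, and $h/(2K)\le h_l\le2h/K$ for large $n$. Put
\[
y_l=S_k(w^l)/h_l,\qquad d_Y=\sum_{l=1}^Ky_l^2 .
\]
We claim that $\sum_Yh_Y\varphi(d_Y)\to0$. Fix $m$ and let $b=A_m(P_k[x])-c_k$. Up to $o(1)$ in norm, $y_l$ is the average of $1_Y\alpha^j(b)$ over the positions $j$ of $w^l$. By convexity of the square,
\[
h\,d_Y\le4K\sum_{j<h}1_Y\alpha^j(b^2)+o(1)\,h1_Y .
\]
Eq. \eqref{tower} now gives $\limsup_n\sum_Yh_Y\varphi(d_Y)\le4K\varphi(b^2)$. Letting $m\to\infty$ proves the claim.

Let $z_Y\le1_Y$ be the central projection on which $\E(d_Y)\le\eps^2/(K+1)$. By the claim and Markov's inequality,
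\begin{equation}\label{bad}
\sum_Yh_Y\,\varphi(1_Y-z_Y)\to0 .
\end{equation}

\noindent\textbf{Step 2: The columns over $z_Y$.} Cut everything down by $z=z_Y$. Let $r$ be the spectral projection of $d_Y$ for $(\eps^2,\infty)$. Then $\E(r)\le z/(K+1)$ and $\norm{y_l(z-r)}\le\eps$, so $\norm{y_l-ry_lr}\le2\eps$.

There are orthogonal projections $r_1,\dots,r_K\le z-r$, each equivalent to $r$. If $\varphi$ is a trace, this follows from comparison, since $\E$ is the center--valued trace. Otherwise $M$ is of type $\mathrm{III}$ by Lemma \ref{type}. Then $z-r$ has central support $z$, and so it is a sum of $K$ projections equivalent to $z$.

Let $u_l\in Mz$ be a self--adjoint unitary that exchanges $r$ and $r_l$ and is the identity on their complement. Replace each $w^l$ by $u_lw^lu_l$. The resulting word $\tilde w$ is $(k-1)$--legal. The operators $u_lry_lru_l$ have orthogonal supports and norm at most $2$, and at most $KR$ summands of $S_k(\tilde w)$ straddle a cut. Therefore, for large $n$,
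\begin{equation}\label{good}
\norm{S_k(\tilde w)}\le2\eps h+4h/K+2KR\le3\eps h .
\end{equation}

These replacements amount to conjugating $x$ by one self--adjoint unitary $u\in M$. It equals $\alpha^{-j}(u_l)$ on $\alpha^{-j}(z_Y)$ when $j$ is a position of $w^l$, and it equals $1$ elsewhere. We have $(u_l-z)^2\le4(r+r_l)$ and $\sum_l\varphi(r+r_l)\le2\varphi(z)$. Hence
\[
\norm{u-1}_\varphi^2\le\sum_Y\frac{2h_Y}{K}\cdot8\varphi(z_Y)\le\frac{16}K .
\]

\noindent\textbf{Step 3: The remaining columns.} By Eqs. \eqref{bad} and \eqref{good}, one large value of $n$ yields a $(k-1)$--legal word $g$ over a nonzero central projection, of length $h_0\ge R/\eps$, with $\norm{S_k(g)}\le3\eps h_0$. Fix $g$, and carry out Steps 1 and 2 for a much larger $n$.

Each $h=h_Y$ has the form $\sum_sm_ss$, where $s\le H$ runs over the lengths of the nonnull columns over $B$. Reducing each $m_s$ modulo $h_0$ gives
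\[
h=qh_0+\sum_sm_s's,\qquad\sum_sm'_ss\le h_0H^2 .
\]
Over $1_Y-z_Y$, replace the column by $q$ transported copies of $g$, followed by $m'_s$ transported copies of the column over $B_s$ for each $s$. This word is $(k-1)$--legal and has length $h$. For large $n$ its sum $S_k$ has norm at most
\[
q(3\eps h_0+2R)+2h_0H^2\le6\eps h .
\]

Let $x'$ be the tuple with the new columns, and put $H_k=3n$. For large $n$ all these columns are $k$--blocks. The elements $x_i'$ and $ux_iu$ agree outside a central projection whose measure tends to $0$ by Eq. \eqref{bad}. So $\norm{x_i'-x_i}_\varphi\le\eps$ for large $n$.
\end{proof}

\subsection{The Jewett--Krieger Theorem}

\begin{theorem}\label{main}
Let $M$ be a von Neumann algebra with separable predual, $\varphi$ a faithful normal state, and $\alpha$ a $\varphi$--preserving automorphism. Then $(M,\varphi,\alpha)$ has a strictly ergodic model if and only if it is ergodic.
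\end{theorem}

\begin{proof}
Necessity was noted in \S2. Let the system be ergodic.

Suppose first that the center has an atom $z$. Its orbit is finite, say of length $p$, and sums to $1$. The automorphism $\alpha^p$ of the factor $Mz$ is ergodic, since $\sum_{j<p}\alpha^j(a)$ is fixed by $\alpha$ whenever $a\in Mz$ is fixed by $\alpha^p$. It has a strictly ergodic model $\B$: use Theorem \ref{factor}, or take $\B=Mz$ in finite dimensions. Put $\A=\bigoplus_{j<p}\alpha^j(\B)$. An invariant state on $\A$ gives weight $1/p$ to $z$ and is determined by its restriction to $\B$. That restriction is $\alpha^p$--invariant, so $\A$ is strictly ergodic.

Now suppose that the center is diffuse. Choose a sequence $(a_i)$ each of whose tails is strongly dense in the self--adjoint part of the unit ball. Start with the empty tuple and the base $X$. At stage $k$, append $a_k$ to the current tuple and apply Proposition \ref{repaint}. This gives a tuple $x^{(k)}$ with $k$--legal columns over a new base.

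For each $i$, the sequence $(x_i^{(k)})_{k\ge i}$ converges strongly to a self--adjoint contraction $x_i$, and $\norm{x_i-a_i}_\varphi\le2^{1-i}$. Hence the unital $C^*$--algebra $\A$ generated by the $\alpha^j(x_i)$, $j\in\mathbb Z$, is a model. Put $N_l=H_l/\eps_l$. By Lemma \ref{uniform},
\[
\norm{A_{N_l}(P_l[x^{(k)}])-c_l}\le12\eps_l\qquad(k\ge l),
\]
and the same bound holds for the strong limit $x$. The translates of the $P_l[x]$ span a dense subspace of $\A$, and all invariant states agree on them.
\end{proof}

\section{Some Consequences}

On a strictly ergodic model, an invariant coupling automatically has the correct marginal. Statements about joinings therefore become statements about norm convergence.

\begin{lemma}\label{extend}
Let $\A$ and $\B$ be models of tracial systems $(M,\varphi,\alpha)$ and $(N,\rho,\theta)$, with $\A$ strictly ergodic. Restriction is a bijection from the joinings of the two systems onto the invariant states of $\A\otimes_{\max}\B^{op}$ whose second marginal is $\rho$.
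\end{lemma}

\begin{proof}
A joining is separately normal by \cite[Theorem 3.3]{BCM}, so it is determined by its restriction. Conversely, let $\omega$ be an invariant state with second marginal $\rho$. Its first marginal is $\varphi$ by strict ergodicity. In the GNS representation of $\omega$, the vector $a\otimes b^{op}$ gives a positive functional on $\A$ dominated by $\norm b^2\varphi(a^*\,\cdot\,a)$. Such vectors span a dense subspace, so the representation of $\A$ extends normally to $M$. The same holds for $\B^{op}$. The resulting state on $M\odot N^{op}$ is invariant by separate normality, and the modular groups are trivial.
\end{proof}

Together with Theorem \ref{main} and Eq. \eqref{KB}, this gives the following criterion.

\begin{corollary}\label{disjoint}
Let $(M,\varphi,\alpha)$ and $(N,\rho,\theta)$ be ergodic tracial systems, and choose strictly ergodic models $\A$ and $\B$. The systems are disjoint if and only if
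\[
\Big\Vert\frac1n\sum_{j<n}\alpha^j(a)\otimes\theta^j(b)^{op}-\varphi(a)\rho(b)\Big\Vert_{\max}\to0\qquad(a\in\A,\ b\in\B).
\]
\end{corollary}

Call a model \textbf{uniquely weakly mixing} if $\frac1n\sum_{j<n}|\psi(\alpha^j(a))-\varphi(a)|\to0$ for every $a\in\A$, uniformly over the states $\psi$. This is the uniform form of the property studied for free shifts in \cite{FM}.

\begin{corollary}\label{uwm}
An ergodic tracial system has a uniquely weakly mixing model if and only if it is disjoint from every system on an abelian von Neumann algebra.
\end{corollary}

\begin{proof}
Let $\A$ be a model, and let $a\in\A$ with $\varphi(a)=0$. The numerical radius is equivalent to the norm, so the defining condition for $a$ is equivalent to
\begin{equation}\label{weights}
\sup_{|c_j|\le1}\Big\Vert\frac1n\sum_{j<n}c_j\alpha^j(a)\Big\Vert\to0 .
\end{equation}
If this holds, then for every element $b$ of an abelian system the averages of $a\otimes b$ tend to $0$ in norm. Thus every joining vanishes at $a\otimes b$, and is the product state.

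Conversely, assume disjointness and take $\A$ from Theorem \ref{main}. Let $Y$ be the space of two--sided sequences in the closed unit disc, with the shift. An invariant state on $\A\otimes C(Y)$ with second marginal $\nu$ extends to a joining with $L^\infty(Y,\nu)$ by Lemma \ref{extend}. It is therefore a product state and vanishes at $a\otimes c_0$, where $c_0$ is the zeroth coordinate. Now Eq. \eqref{KB} gives Eq. \eqref{weights}.
\end{proof}

The last result needs no trace. For a given uniquely ergodic system, arguments of this kind are due to Robinson \cite{Ro} and, in the noncommutative case, to Fidaleo \cite{Fi}. What is new is that a suitable model always exists.

\begin{corollary}\label{ww}
Let $\mathfrak M$ be ergodic, and suppose that $M$ is a factor or that $\mathfrak M$ is weakly mixing. There is a model $\A$ such that $\frac1n\sum_{j<n}\bar\lambda^j\alpha^j(a)$ converges in norm for all $a\in\A$ and $\lambda\in\mathbb T$. If $K\subseteq\mathbb T$ is closed and $\varphi(t_\lambda^*a)=0$ for all $\lambda\in K\cap\Lambda$, these averages tend to $0$ uniformly in $\lambda\in K$.
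\end{corollary}

\begin{proof}
By Theorems \ref{factor} and \ref{main}, there is a strictly ergodic model $\A$ containing all eigenoperators; in finite dimensions take $\A=M$. For $\lambda\in\Lambda$ the averages equal $t_\lambda A_n(t_\lambda^*a)$, and so they converge. It remains to prove the second assertion, which covers $\lambda\notin\Lambda$.

Let $K\times\mathbb T$ carry the map $(\lambda,\zeta)\mapsto(\lambda,\bar\lambda\zeta)$. By Eq. \eqref{KB} and the Krein--Milman theorem, it suffices to show that every extreme invariant state $\omega$ on $\A\otimes C(K\times\mathbb T)$ vanishes at $a\otimes\zeta$. Functions of $\lambda$ are central and invariant, so $\omega$ is concentrated on a single value of $\lambda$. The functional $\psi(b)=\omega(b\otimes\zeta)$ then satisfies $\psi\circ\alpha=\lambda\psi$. By strict ergodicity and the Cauchy--Schwarz inequality, $|\psi(b)|\le\norm b_\varphi$. So $\psi$ is given by a vector in the $\lambda$--eigenspace of $L^2(M,\varphi)$. It is therefore zero or a multiple of $\varphi(t_\lambda^*\,\cdot\,)$, and $\psi(a)=0$.
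\end{proof}

\begin{remark}
\emph{We do not claim that the models constructed here are invariant under the modular group, or that they are nuclear when $M$ is injective. It would be interesting to know whether either can be arranged, and whether Theorem \ref{main} extends to actions of amenable groups.}
\end{remark}

\end{document}
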